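# A universal numerical ampleness criterion for hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassett and Tschinkel showed that the primitive extremal curve classes on a fourfold of $K3^{[2]}$ type have Beauville–Bogomolov square at least $-5/2$, and deduced a numerical criterion for ampleness. We prove an explicit bound of this kind in every dimension and for every deformation type, known or not. In dimension $2n$, with Fujiki constant $c$ and $b_2\ge5$, the square exceeds $-6n\,c^{1/n}$. This is optimal up to an absolute factor. A second explicit bound holds for all $b_2$ and gives a proof of the Morrison–Kawamata cone conjecture without ergodic theory. For lines in a Lagrangian $\mathbb P^n$ we prove a sharp bound, again for every deformation type.

## 1. Introduction

Let $X$ be a compact irreducible hyperkähler manifold of dimension $2n$. Let $q$ be the primitive integral Beauville–Bogomolov form on $\Lambda=H^2(X,\mathbb Z)$, and normalize the Fujiki constant $c$ by
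$$\int_X\alpha^{2n}=c\,(2n-1)!!\,q(\alpha)^n .$$
Thus $c=1$ for $K3^{[n]}$ type. We identify $H_2(X,\mathbb Z)/\text{torsion}$ with $\Lambda^\vee\subset\Lambda_{\mathbb Q}$, so that $\alpha\cdot R=q(\alpha,R)$.

A *wall class* is a primitive $R\in\Lambda^\vee$ that is MBM in the sense of [AV15]. This means that $R$ has type $(1,1)$, that $q(R)<0$, and that, up to monodromy, $R^\perp$ contains a facet of the Kähler cone of a bimeromorphic model of $X$. If $X$ is projective, every extremal ray of negative square of the Mori cone is generated by a wall class. A lower bound for $q(R)$ therefore gives a numerical ampleness criterion.

### Previous results

Hassett and Tschinkel [HT09] proved $q(R)\ge-5/2$ for $K3^{[2]}$ type. In [HT10] they proposed that such a bound governs the ample cone in every deformation type, with lines in a Lagrangian $\mathbb P^n$ as the extreme case.

* **Known deformation types.** The wall classes have been determined type by type. For $K3^{[n]}$ type the sharp bound is $-(n+3)/2$ [BM14, BHT15, Mo15]. The other types are treated in [Yo16, MR21, MO22]. Fourfolds with $b_2=23$ are of $K3^{[2]}$ type [FWZ26]; that paper also reports a claimed classification of fourfolds with $b_2\geq5$.
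* **Arbitrary deformation type.** Amerik and Verbitsky [AV17, AV20] proved that $q(R)$ is bounded in each deformation type with $b_2\ge5$. Their proof uses Ratner and Mozes–Shah theory and gives no explicit bound. The finiteness of deformation types with $b_2\ge 5$ [EM26, Corollary 1.3] makes the bound depend only on $n$, but it remains ineffective.
* **Divisorial walls.** Explicit bounds are known for prime exceptional divisors; see [KMPP19].

To my knowledge, no explicit bound for the walls of small contractions was known in arbitrary deformation type.

### New results

**Theorem A.** *If $b_2(X)\ge5$, every wall class satisfies*
$$-q(R)<\frac{16}{e}\,n\,c^{1/n}<6n\,c^{1/n}.$$

Equivalently, if $q$ is rescaled to have Fujiki constant $1$, the dual form exceeds $-6n$ on every wall class. The value $-(n+3)/2$ occurs for $K3^{[n]}$ type, so in every dimension the bound is optimal up to a factor less than $12$.

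**Corollary (ampleness criterion).** *Let $b_2(X)\ge5$ and let $g$ be a Kähler class. Let $D$ be a real $(1,1)$-class with $q(D)>0$ and $q(D,g)>0$. Suppose that $D\cdot R>0$ for every $R\in\Lambda^\vee$ of type $(1,1)$ with*
$$g\cdot R>0\qquad\text{and}\qquad -6n\,c^{1/n}<q(R)<0 .$$
*Then $D$ is Kähler. In particular, $D$ is ample if it is a divisor class.*

The proof of Theorem A uses the hyperkähler SYZ theorem, proved independently in the recent preprints [OAI26] and [EM26]. The next two theorems do not use it.

**Theorem B.** *Let $X$ be arbitrary, let $d=|\operatorname{disc}\Lambda|$, and let $R$ be a wall class. There is an integer $1\le k\le n$ such that, with $m=n-k$,*
$$|q(R)|^k\le 2^k\,k!\,c\,(2m-1)!!\,\bigl(2d^{1/(b_2-2)}\bigr)^m .$$
*If $\Lambda$ contains the sum $U\oplus U$ of two hyperbolic planes, then moreover $|q(R)|\le2\,(k!\,c)^{1/k}$.*

Boundedness of wall classes implies the cone conjecture [AV15, MY15]. The short proof of Theorem B in §§3–4 thus replaces the ergodic theory in [AV17, AV20]. It also covers $b_2=4$.

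If $c=1$ and $\Lambda\supset U\oplus U$, Theorem B gives $|q(R)|\le 2(n!)^{1/n}\le n+1$. For the $K3^{[2]}$ lattice, the only values of $q$ on $\Lambda^\vee$ in $[-2\sqrt2,0)$ are $-\frac12,-2,-\frac52$, which is exactly the list of [HT09]. For the $K3^{[3]}$ lattice one likewise recovers the sharp bound $-3$.

Define $r_X>0$ by $\int_Xc_2(X)\,\alpha^{2n-2}=24\,r_X\,c\,(2n-3)!!\,q(\alpha)^{n-1}$. For $K3^{[n]}$ type, $r_X=(n+3)/4$.

**Theorem C.** *Let $\ell$ be the class of a line in a submanifold $P\cong\mathbb P^n$ of an arbitrary $X$. Then*
$$q(\ell)\ge-\frac{(n+3)^2}{8\,r_X}.$$
*If equality holds, then $X$ has, up to scaling $q$, the Riemann–Roch polynomial of $K3^{[n]}$:*
$$\chi(L)=\binom{\frac{n+3}{8r_X}\,q(L)+n+1}{n}.$$

So when $q$ is scaled to make $r_X=(n+3)/4$, the Hassett–Tschinkel constant $-(n+3)/2$ is the sharp bound for Lagrangian lines over all deformation types.

We do not determine which classes within these bounds are wall classes, and we do not claim that the constant $16/e$ is sharp.

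### Method

The manifolds on the two sides of a wall are related by Huybrechts' limit of graphs of isomorphisms. This is an effective cycle with the intersection numbers of the diagonal. Testing it against nef isotropic classes shows that a certain degree $\delta$ of an exceptional component is at most a constant times $|q(R)|^{-k}$. An integrality property of $\delta$ then gives Theorem B.

To remove the dependence on the lattice, we pass to a fibre square of that component. It carries an integer $I\geq 0$ which is at most $c\,(16n/e)^n|q(R)|^{-n}$. A Lagrangian fibration shows that $I\neq0$.

## 2. Results used

On a product, $\alpha_i$ denotes the pullback of $\alpha$ by the $i$-th projection $p_i$. Fix a connected component $\mathfrak M$ of the moduli space of marked manifolds containing $X$, and identify the second cohomology of its members with $\Lambda$.

**(F1) Chambers** [Hu99, Ve13, Ma11, AV15]. The period map of $\mathfrak M$ is a surjective local isomorphism. A wall class remains one on every member of $\mathfrak M$ on which it has type $(1,1)$. The members with a given period share a positive cone $\mathcal C$. They correspond bijectively, through their Kähler cones, to the chambers cut out in $\mathcal C$ by the hyperplanes $R^\perp$, where $R$ runs over the wall classes of type $(1,1)$.

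**(F2) The limit cycle** [Ve13], [Hu99, proof of Theorem 4.3]. If $X,X'\in\mathfrak M$ have the same period, there is an effective $2n$-dimensional cycle $\Gamma$ on $X\times X'$ which is a limit of graphs of isomorphisms of marked manifolds. Hence
$$\int_\Gamma(\alpha_1+\beta_2)^{2n}=\int_X(\alpha+\beta)^{2n}\qquad(\alpha,\beta\in\Lambda_{\mathbb C}).$$

**(F3)** [Bo96]. If $\gamma\in\Lambda_{\mathbb C}$ and $q(\gamma)=0$, then $\gamma^{n+1}=0$.

**(F4) Nef classes.** Let $A,B,C$ be nef classes on a compact Kähler manifold of dimension $2n$.

* (a) The reverse Khovanskii–Teissier inequality holds [LX17, Theorem 5.7]:
$$(A^{2n})(B^nC^n)\le\tbinom{2n}{n}(A^nB^n)(A^nC^n).$$
* (b) If $A,B$ are big and $A^jB^{2n-j}$ is independent of $j$, then $A=B$ [FX19].
* (c) A $(1,1)$-class is nef if its pullback by a surjective morphism of compact Kähler manifolds is nef [Pa98].

**(F5) Fibrations.** A multiple of a nonzero nef isotropic integral class on a projective hyperkähler manifold $Y$ defines a Lagrangian fibration $f:Y\to S$ [OAI26], [EM26, Theorem 1.2]. The base $S$ is normal and projective. The fibres are connected of pure dimension $n$, and the smooth ones are abelian varieties [Mat00]. The period map of $f$ is either constant or generically immersive [Ba25]. Under the identification $T_bS\cong H^{1,0}(Y_b)$, its differential is a symmetric cubic form [DM96].

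We also use the following pointwise positivity.

**(P)** Let $\varphi$ be a holomorphic form of even degree on a compact Kähler manifold, and let $W$ be an irreducible subvariety. The integral over $W$ of $\varphi\bar\varphi$ times a product of nef classes is nonnegative. If these classes are Kähler, the integral vanishes only if $\varphi$ vanishes on $W_{\rm reg}$.

## 3. Lagrangian correspondences at a wall

Fix a wall class $R$ and put
$$Q=-q(R),\qquad \lambda=-R/Q,\qquad N=R^\perp\subset\Lambda_{\mathbb Q}.$$
Then $\lambda\cdot R=1$ and $q(\lambda)=-1/Q$, and $N$ has signature $(3,b_2-4)$. Since $R$ is primitive, there is $M\in\Lambda$ with $M\cdot R=1$. Note that $M-\lambda\in N$.

Call a period $[\sigma]\in\mathbb P(N_{\mathbb C})$ *generic* if:

1. $\sigma$ lies in no proper subspace of $N_{\mathbb C}$ defined over $\mathbb Q$;
2. every rational polynomial on $N$ that is invariant under the rotations of the plane $\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ is a polynomial in $q$.

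A very general period is generic. For (2), note that the infinitesimal rotations of the planes in any nonempty open set span $\mathfrak{so}(N_{\mathbb R})$. So each of the countably many rational polynomials that are not $SO(N)$-invariant excludes only a nowhere dense analytic set of periods.

Fix a generic period. The only wall classes of type $(1,1)$ are $\pm R$. By (F1), exactly two members of $\mathfrak M$ have this period. We now call them $X$ and $X'$. Their Kähler cones are $\{\omega\in\mathcal C:\omega\cdot R>0\}$ and $\{\omega\in\mathcal C:\omega\cdot R<0\}$ respectively.

Choose $\eta\in\mathcal C\cap N_{\mathbb R}$ with $q(\eta)=1/Q$, and put
$$a=\eta+\lambda,\qquad a'=\eta-\lambda,\qquad\text{so that}\quad q(a)=q(a')=0,\quad q(a,a')=2/Q .$$
On $X$, the classes $\eta$ and $a$ are nef and $2\eta+\lambda$ is Kähler. On $X'$, the classes $\eta$ and $a'$ are nef and $2\eta-\lambda$ is Kähler.

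Let $Y_1,Y_2\in\{X,X'\}$. A *Lagrangian correspondence* is an irreducible $2n$-dimensional subvariety $W\subset Y_1\times Y_2$ on which $\sigma_1-\sigma_2$ vanishes. We compute on a Kähler resolution $\widetilde W$. Put $u_i=\lambda_i$ if $Y_i=X$, and $u_i=-\lambda_i$ if $Y_i=X'$.

**Lemma 3.1.** *Let $W$ be a Lagrangian correspondence.*

* *(a) The images $p_1(W)$ and $p_2(W)$ have the same codimension $k=k(W)$. The form $\sigma_1$ has generic rank $2m$ on $W$, where $m=n-k$.*
* *(b) For $\alpha\in N_{\mathbb C}$ we have $\alpha_1=\alpha_2$ in $H^2(\widetilde W)$. We denote this class by $\alpha$.*
* *(c) If $\xi$ is a sum of rational Hodge classes on $\widetilde W$, the function $\alpha\mapsto\int e^\alpha\xi$ on $N_{\mathbb C}$ is a polynomial in $q(\alpha)$ of degree at most $m$. In particular, $\xi$ times a product of more than $2m$ classes of $N_{\mathbb C}$ has integral zero.*
* *(d) Let $r+s=2k$ and $\alpha\in N_{\mathbb C}$. Then $\int_W\alpha^{2m}u_1^ru_2^s=0$ unless $r=s=k$, and*
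$$\int_W\alpha^{2m}u_1^ku_2^k=\delta(W)\,(2m-1)!!\,q(\alpha)^m\qquad\text{for a constant }\delta(W)>0 .$$

*Proof.* (a) Let $L\subset V_1\oplus V_2$ be the tangent space to $W$ at a general point. Since $L$ is Lagrangian,
$$L\cap V_i=(p_iL)^\perp. \tag{3.1}$$
So $p_1L$ is coisotropic, and $\operatorname{codim}p_1L=\dim(L\cap V_1)=\operatorname{codim}p_2L$. On a coisotropic subspace of codimension $k$, the symplectic form has rank $2n-2k$.

(b) The kernel of $\alpha\mapsto\alpha_1-\alpha_2$ is defined over $\mathbb Q$ and contains $\sigma$. Apply condition (1).

(c) The function is a rational polynomial invariant under the Hodge circle. By condition (2) it is a polynomial in $q$. To bound its degree, evaluate at multiples of $\sigma+\bar\sigma$. Only powers of $\sigma\bar\sigma$ contribute, and $\sigma^{m+1}=0$ on $\widetilde W$.

(d) If $r>k$, then $\alpha^{2m}u_1^r$ is pulled back by $p_1$, and $2m+r>n+m=\dim p_1(W)$. So the integral vanishes. The case $s>k$ is symmetric. By (c), the formula holds with some constant $\delta(W)$.

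The class $4\eta+u_1+u_2$ comes from a Kähler class on $Y_1\times Y_2$. By (P) and (c),
$$0<\int_W(\sigma+\bar\sigma)^{2m}(4\eta+u_1+u_2)^{2k}=\binom{2k}{k}\delta(W)\,(2m-1)!!\,q(\sigma+\bar\sigma)^m .$$
Hence $\delta(W)>0$. ∎

**Proposition 3.2.** *There is a Lagrangian correspondence $W\subset X\times X'$ with $k=k(W)\ge1$ and*
$$\delta(W)\le c\,k!\,(2/Q)^k. \tag{3.2}$$

*Proof.* Write the cycle of (F2) as $\Gamma=\sum n_iW_i$ with $n_i\ge1$. Put $\tau=\sigma_1-\sigma_2$, and let $H=(2\eta+\lambda)_1+(2\eta-\lambda)_2$, a Kähler class on $X\times X'$. By (F2), $\int_\Gamma\tau\bar\tau H^{2n-2}=0$. By (P), every $W_i$ is therefore a Lagrangian correspondence.

Suppose that $k(W_i)=0$ for all $i$. Since $\Gamma$ has degree one over $X$, it is then a single reduced component $W$. For small $\varepsilon>0$, the classes $H$ and $H+\varepsilon(\lambda_1-\lambda_2)$ are nef and big on $\widetilde W$. By (F2), all their mixed intersection numbers are equal. By (F4b), $\lambda_1=\lambda_2$ on $\widetilde W$. Hence $p_1^*a'=p_2^*a'$ is nef, and by (F4c) the class $a'$ is nef on $X$. This contradicts $a'\cdot R=-1$.

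So some component $W$ has $k\ge1$. Put $m=n-k$ and $s=\sigma+\bar\sigma$. By (P), the class $s_1^{2m}a_1^k(a'_2)^k$ has nonnegative integral on every $W_i$. By Lemma 3.1, its integral on $W$ is $\delta(W)(2m-1)!!\,q(s)^m$. By (F2) and the Fujiki relation, its integral on $\Gamma$ is
$$\int_Xs^{2m}a^k(a')^k=c\,(2m-1)!!\,q(s)^m\,k!\,q(a,a')^k .$$
Since $q(a,a')=2/Q$, this gives (3.2). ∎

## 4. Proof of Theorem B

Take $W$ as in Proposition 3.2. It remains to bound $\delta=\delta(W)$ from below.

The integral classes $M_1$ and $-M_2$ differ from $u_1$ and $u_2$ by classes in $N$. By Lemma 3.1, for every $\alpha\in N\cap\Lambda$,
$$\delta\,(2m-1)!!\,q(\alpha)^m=\int_W\alpha^{2m}M_1^k(-M_2)^k\in\mathbb Z .$$
Thus $\delta\,(2m-1)!!\,g^m\ge1$, where $g$ is the gcd of the values $q(\alpha)$ on $N\cap\Lambda$.

Let $t$ be the gcd of the values of the bilinear form on $N\cap\Lambda$. Then $g$ divides $2t$. Also $t^{b_2-2}$ divides $d$, because each term of the Gram determinant of $\Lambda=(N\cap\Lambda)+\mathbb ZM$ has at most two factors involving $M$. So $g\le2d^{1/(b_2-2)}$, and (3.2) gives the first inequality.

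Now suppose that $\Lambda\supset U\oplus U$. We show that $\delta$ is an integer; then $\delta\geq1$, and (3.2) gives the second inequality.

Identify $U\oplus U$ with the integer $2\times2$ matrices, with quadratic form $2\det$. On this unimodular lattice, pairing with $R$ is pairing with some matrix. That matrix can be diagonalized by the isometries $SL_2(\mathbb Z)\times SL_2(\mathbb Z)$. Hence $R$ is orthogonal to a copy of $U$. Write $\Lambda=U\oplus U^\perp$, choose $M\in U^\perp$, and put $\beta=M-\lambda\in N$.

For $\alpha\in U$, the number
$$F(\alpha)=\int_{\widetilde W}e^\alpha\,(e^{M_1}-1)^k\,(e^{-M_2}-1)^k\operatorname{td}(\widetilde W)$$
is an integer, by the index theorem applied to topological line bundles. It is a linear combination of integrals
$$\int e^{\alpha+j\beta}\,e^{ru_1+su_2}\operatorname{td}(\widetilde W),\qquad j,r,s\in\mathbb Z .$$
We have $q(\alpha+j\beta)=q(\alpha)+j^2q(\beta)$. So by Lemma 3.1(c), $F(\alpha)$ is a polynomial of degree at most $m$ in $x=q(\alpha)/2$. Its top term is
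$$\frac1{(2m)!}\int\alpha^{2m}M_1^k(-M_2)^k=\delta\,\frac{x^m}{m!}.$$
As $x$ takes every integer value on $U$, the $m$-th finite difference $\delta$ is an integer. ∎

## 5. An integer attached to the wall

We first replace $W$ by a self-correspondence, analogous to a component of the Steinberg variety.

**Lemma 5.1.** *Let $W$ be as in Proposition 3.2. For $Y=X$ or $Y=X'$, there is a Lagrangian correspondence $\Sigma\subset Y\times Y$ with $k(\Sigma)=k(W)$ and $\delta(\Sigma)\le\delta(W)$.*

*Proof.* Let $\widetilde W\to Z$ be the Stein factorization of $p_2$. Let $F$ be a general fibre, of dimension $k$, and put $\nu=\int_Fu_1^k$. By Lemma 3.1(b), classes in $N$ vanish on $F$. So $\nu=\int_F(2\eta+\lambda)_1^k>0$. Define $F'$ and $\nu'=\int_{F'}u_2^k>0$ in the same way from $p_1$. By symmetry we may assume $\nu\le\nu'$.

Let $\Xi$ be a resolution of the component of $\widetilde W\times_Z\widetilde W$ that dominates $Z$. It has dimension $2n+k$. It maps generically injectively to $X\times X\times X'$, with image a set of triples $(x,y,z)$ such that $(x,z),(y,z)\in W$. Let $\Sigma$ be its image in $X\times X$.

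On $\Xi$ we have $\sigma_1=\sigma_3=\sigma_2$, so $\sigma_1-\sigma_2$ vanishes on $\Sigma$ and $\dim\Sigma\le2n$. Also $\Sigma$ projects onto $p_1(W)$ with fibres of dimension at least $k$. Hence $\dim\Sigma=2n$, and $\Sigma$ is a Lagrangian correspondence with $k(\Sigma)=k$.

Let $G$ be the fibre of $\Xi\to\Sigma$ over a general point $(x,y)$. It has dimension $k$, and it maps generically finitely into the fibre of $\widetilde W\to p_1(W)$ over $x$. So it covers a component of that fibre, and $\nu'':=\int_G(-\lambda_3)^k\ge\nu'$.

Now compute $\int_\Xi\alpha^{2m}\lambda_1^k\lambda_2^k(-\lambda_3)^k$, for $\alpha\in N$, in two ways: along the fibres of $(x,y,z)\mapsto(x,z)$, and along those of $\Xi\to\Sigma$. This gives $\nu\,\delta(W)=\nu''\,\delta(\Sigma)$. Since $\nu\le\nu''$, we get $\delta(\Sigma)\le\delta(W)$. ∎

Replacing $R$ by $-R$ exchanges $X$ and $X'$, so we assume $\Sigma\subset X\times X$. Put $\delta=\delta(\Sigma)$ and
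$$I=(-1)^n\int_\Sigma(M_1-M_2)^{2n}\in\mathbb Z .$$

**Lemma 5.2.** *For $l,\omega\in\Lambda_{\mathbb R}$ with $q(l)=0$,*
$$\binom{2n}{n}\int_\Sigma l_1^n\,l_2^n=(l\cdot R)^{2n}\,I, \tag{5.1}$$
$$\int_\Sigma l_1^n\,\omega_1^m\,l_2^k=\frac{n!}{k!}\,\delta\,q(l,\omega)^m\,(l\cdot R)^{2k}. \tag{5.2}$$
*Formula (5.2) also holds with the indices $1,2$ exchanged.*

*Proof.* By Lemma 3.1(b), $l_1-l_2=(l\cdot R)(M_1-M_2)$ on $\widetilde\Sigma$. Raise this to the power $2n$ and use (F3) to get (5.1).

For (5.2), consider the form $\Phi(\gamma)=\int_\Sigma\gamma_1^{n+m}\lambda_2^k$, of degree $2m+k$ on $\Lambda_{\mathbb C}$. By (F3), its derivatives of order less than $m$ vanish on the irreducible quadric $q=0$. So $q^m$ divides $\Phi$. Write $\gamma=\alpha+t\lambda$ with $\alpha\in N_{\mathbb C}$ and $t=\gamma\cdot R$. By Lemma 3.1(c), $t^k$ divides $\Phi$. Hence $\Phi$ is a constant multiple of $q^mt^k$. Lemma 3.1(d) computes the coefficient of $t^k$, and we find
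$$\Phi(\gamma)=\frac{(n+m)!}{k!\,m!\,2^m}\,\delta\,q(\gamma)^m(\gamma\cdot R)^k .$$
Put $\gamma=l+x\omega$ and compare coefficients of $x^m$:
$$\int_\Sigma l_1^n\omega_1^m\lambda_2^k=\frac{n!}{k!}\,\delta\,q(l,\omega)^m(l\cdot R)^k .$$
Finally, $l_2-(l\cdot R)\lambda_2$ comes from $N_{\mathbb R}$, so it is also a pullback by $p_1$. Its product with $l_1^n\omega_1^m$ vanishes, because $\dim p_1(\Sigma)=n+m$. This gives (5.2). ∎

**Proposition 5.3.** *We have $\displaystyle I\le\frac{2^n\,(2n)!}{k!\,m!}\cdot\frac{c}{Q^n}$.*

*Proof.* For $t>0$, the class $A=\eta+t(a_1+a_2)$ is nef on $\widetilde\Sigma$. By Lemma 3.1 and $q(\eta)=1/Q$,
$$A^{2n}=\frac{(2n)!\,\delta}{(k!)^2\,m!\,2^mQ^m}\,t^{2k}+O(t^{2k+1}).$$
By (F3), $A^na_1^n=(\eta+ta_2)^na_1^n$. The terms with fewer than $k$ factors $a_2$ vanish, because $\dim p_1(\Sigma)=n+m$. By (5.2) with $l=a$ and $\omega=\eta$,
$$A^na_1^n=\frac{(n!)^2\,\delta}{(k!)^2\,m!\,Q^m}\,t^k+O(t^{k+1}).$$
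The same expansion holds for $A^na_2^n$.

Apply (F4a) with $B=a_1$ and $C=a_2$, divide by $t^{2k}$, and let $t\to0$. Together with (5.1), this gives
$$I=\binom{2n}{n}\int_\Sigma a_1^na_2^n\le\frac{(2n)!\,2^m\,\delta}{(k!)^2\,m!\,Q^m}.$$
Now use $\delta\le c\,k!\,(2/Q)^k$, from Lemma 5.1 and (3.2). ∎

It remains to prove that $I>0$. This is the only step that uses Lagrangian fibrations.

## 6. Simple fibres

Varvak [Va26] proves a stronger statement than the next one for a general Lagrangian fibration with $b_2\ge7$, also by excluding local monodromies that permute the factors of the fibre. We need a projective version that includes $b_2=5,6$, so we give a proof. Step 2 is known; see [Va26, §3].

**Proposition 6.1.** *Let $Y$ be a projective hyperkähler manifold of Picard number two. Suppose that its rational transcendental Hodge structure $T(Y)$ has only scalar endomorphisms. Then the very general fibre of a Lagrangian fibration $f:Y\to S$ is a simple abelian variety.*

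*Proof.* We may assume $n\ge2$. Let $S^\circ\subset S_{\rm reg}$ be the locus over which $f$ is smooth, and let $l$ be the pullback of an ample class of $S$. Put $V=H^1(Y_b,\mathbb Q)$ for a very general $b\in S^\circ$.

Restriction to $Y_b$ kills $\sigma$, hence $T(Y)$, and it kills $l$. By Deligne's invariant cycle theorem, the monodromy invariants in $\bigwedge^2V$ form a line. Hence no proper nonzero Hodge substructure of $V$ is monodromy invariant, and the monodromy is nontrivial.

**Step 1: generators of the monodromy.** Since $Y$ is simply connected and the fibres are connected, $\pi_1(S^\circ)$ is generated by the images of loops around the prime divisors $D\subset Y\setminus f^{-1}(S^\circ)$. Call the resulting operators $\theta$ on $V$ *local generators*.

For such a $D$, equidimensionality shows that $f(D)$ is a divisor. The class of $D$ vanishes on $Y_b$, so it is a multiple of $l$. Consequently $D$ contains every fibre it meets. Otherwise, by connectedness, some curve in a fibre would have positive intersection with $D$.

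Choose coordinates $z_1,\dots,z_n$ centred at a general point of $f(D)=\{z_1=0\}$. Let $\mathcal Y$ be the preimage of a small disc in the $z_1$-axis. By Sard's theorem, we may assume that the differentials of $z_2\circ f,\dots,z_n\circ f$ are independent along $\mathcal Y$. We may also assume that the central fibre of $\mathcal Y$ is $\mu Y_0$ with $Y_0$ reduced, where $\mu=\operatorname{ord}_D(z_1\circ f)$. Then $\mathcal Y$ is smooth with trivial canonical bundle, and $\theta$ is the $\mu$-th power of its monodromy.

**Step 2: $\operatorname{rank}(\theta-1)\le2$.** The Hamiltonian vector fields of $z_2\circ f,\dots,z_n\circ f$ commute, preserve the fibres, and are pointwise independent. Let $G\subset\operatorname{Aut}^0(Y_0)$ be the Zariski closure of the group generated by their flows. It is connected and commutative. A closed orbit $E\subset Y_0$ is therefore an abelian variety of dimension at least $n-1$.

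Pull back a Kähler class by the action $G\times Y_0\to Y_0$ and take slant products with $H_1(G,\mathbb R)$. This gives classes in $H^1(Y_0,\mathbb R)$. Their restrictions span $H^1(E,\mathbb R)$, because $H_1(G,\mathbb R)\to H_1(E,\mathbb R)$ is onto and the Kähler class is nondegenerate on $E$. As $\mathcal Y$ retracts onto $Y_0$, we get $b_1(\mathcal Y)\ge2n-2$.

The group $H_1(\mathcal Y\setminus Y_0,\mathbb R)$ is spanned by the homology of a smooth fibre and a small loop around $Y_0$. It surjects onto $H_1(\mathcal Y,\mathbb R)$, where the loop dies. So $H^1(\mathcal Y,\mathbb Q)$ injects into $V^\theta$, which proves the claim.

**Step 3: $\theta$ does not have order two.** Suppose it does. Let $\mathcal Y'$ be the normalized base change of $\mathcal Y$ by $z_1=t^\mu$. It is étale over $\mathcal Y$. So it is smooth, with trivial canonical bundle, reduced central fibre, and monodromy $\theta$.

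Work over $\mathbb C[[t]]$. The generic fibre of $\mathcal Y'$ has a rational point by Hensel's lemma, so it is an abelian variety. By the Néron–Ogg–Shafarevich criterion, it extends to an abelian scheme $\mathcal A$ over $\mathbb C[[t^{1/2}]]$. The Galois involution $\iota$ acts on $\mathcal A$, and it acts on $H^1(\mathcal A_0)$ by $\theta$. By Step 2, its eigenvalues on $\operatorname{Lie}\mathcal A_0$ are $-1,1,\dots,1$. It also sends $t^{1/2}$ to $-t^{1/2}$.

Thus $\mathcal A/\iota$ has trivial canonical bundle and transversal $A_1$ singularities. Its crepant resolution is a regular proper model with trivial canonical bundle, and the component $\mathcal A_0/\iota$ of its central fibre has multiplicity two. Two regular proper models with trivial canonical bundle are isomorphic in codimension one. This contradicts the reducedness of the central fibre of $\mathcal Y'$.

**Step 4: the period map is not constant.** Suppose it is. Then the monodromy group is finite and preserves the Hodge structure on $V$. Choose a local generator $\theta\ne1$. By Step 2, it has exactly one eigenvalue $\zeta\ne1$ on $H^{1,0}$.

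Let $J\to S^\circ$ be the Albanese scheme. The sum of the conjugates of $\theta$, plus a large integer, commutes with the monodromy and defines an isogeny $\psi$ of $J$ over $S^\circ$.

Since $Y$ is projective, there is an $S^\circ$-morphism $f^{-1}(S^\circ)\to J$ which is an isogeny on each fibre. It induces an isomorphism on rational cohomology. So $W_2H^2(J,\mathbb Q)$ is the sum of $T(Y)$ and a part of type $(1,1)$. In particular, a smooth compactification of $J$ has a unique holomorphic two-form $\sigma_J$ up to scale. It pulls back to a multiple of $\sigma$, so it is symplectic on $J$ with Lagrangian fibres.

By hypothesis, $\psi^*$ acts on $T(Y)$ by a rational scalar $\kappa$. Hence $\psi^*\sigma_J=\kappa\sigma_J$. The form $\sigma_J$ pairs $\operatorname{Lie}J_b$ perfectly with $T_bS$, and $\psi$ acts trivially on the base. So $\psi$ acts on $\operatorname{Lie}J_b$ by $\kappa$. Taking traces shows that $\zeta$ is rational, so $\zeta=-1$. Then $\theta$ has order two, contradicting Step 3.

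**Step 5: conclusion.** By (F5) and Step 4, the symmetric cubic form $C$ on $H^{1,0}(Y_b)$ has zero kernel. Since $b$ is very general, every $\phi\in\operatorname{End}(Y_b)_{\mathbb Q}$ extends to nearby fibres. So it commutes with the differential of the period map:
$$C(x,\phi y,z)=C(x,y,\phi^\dagger z),$$
where $\dagger$ is the Rosati involution. By the symmetry of $C$, any two endomorphisms $\phi,\chi$ satisfy
$$C(x,\phi\chi y,z)=C(\phi^\dagger x,\chi y,z)=C(\phi^\dagger x,y,\chi^\dagger z)=C(x,\phi y,\chi^\dagger z)=C(x,\chi\phi y,z).$$
Hence $\operatorname{End}(Y_b)_{\mathbb Q}$ is commutative. So $V$ is a direct sum of pairwise non-isomorphic simple Hodge structures, and the monodromy permutes them.

Suppose there is more than one summand. Then $\theta V'\ne V'$ for some summand $V'$ and some local generator $\theta$. So $\theta-1$ is injective on $V'$. By Step 2, $\dim V'=2$ and $\operatorname{im}(\theta-1)=(\theta-1)V'$.

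For $v\in V'$, write $(\theta-1)\theta v=(\theta-1)v'$ with $v'\in V'$. Then
$$\theta^2v=\theta(v+v')-v'\in\theta V'\oplus V'.$$
The summand $\theta^2V'$ differs from $\theta V'$, so it equals $V'$. It follows that $v'=-v$ and $\theta^2v=v$. Therefore $\theta=-1$ on $\operatorname{im}(\theta-1)$, that is, $\theta^2=1$. This contradicts Step 3. ∎

## 7. Proof of Theorem A and the Corollary

### Choice of the period

Since $b_2\ge5$, Meyer's theorem shows that $\Lambda_{\mathbb Q}$ is spanned by isotropic vectors. Choose one that is not orthogonal to $R$. Together with $R$ it spans a rational hyperbolic plane $\Pi$. The complement $\Pi^\perp\subset N$ has signature $(2,b_2-4)$ and dimension at least three.

Let $\sigma_0$ be a very general period in $\mathbb P(\Pi^\perp_{\mathbb C})$. The members of $\mathfrak M$ with this period have rational Picard group $\Pi$, and so are projective [Hu99]. Their transcendental Hodge structure has only scalar endomorphisms, since $\sigma_0$ is not an eigenvector of any non-scalar rational endomorphism of $\Pi^\perp$.

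The form $q|_\Pi$ is a product of two rational linear forms. By Theorem B, $\Pi$ therefore contains only finitely many wall classes. The closure of $\mathcal C\cap\Pi_{\mathbb R}$ is spanned by integral isotropic classes $l_\pm$ with $\pm\, l_\pm\cdot R>0$. By (F1), there are $Y_\pm\in\mathfrak M$ with period $\sigma_0$ such that $l_\pm$ is nef on $Y_\pm$. Their Kähler cones lie on opposite sides of $R^\perp$.

Restrict the Kuranishi families of $Y_\pm$ to a small ball $\Delta$ of periods in $\mathbb P(N_{\mathbb C})$ around $\sigma_0$. Over a generic period in $\Delta$, their fibres are the manifolds $X$ and $X'$ of §3.

The relative cycle spaces of the fibre squares of these families have countably many irreducible components. Each is proper over $\Delta$ by Bishop's theorem, since the volume of a cycle in a Kähler fibre depends only on its class. Choose the generic period outside the images of the components that do not surject onto $\Delta$.

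Now carry out §§3 and 5 at this period, changing the sign of $R$ if necessary. Put $Y=Y_+$ and $l=l_+$. Then $\Sigma$ specializes to an effective cycle $\Sigma_0$ on $Y\times Y$ with the same intersection numbers. Let $f:Y\to S$ be the Lagrangian fibration defined by $l$, which exists by (F5). By Proposition 6.1, its very general fibre is simple.

**Proposition 7.1.** *We have $I\ge1$.*

*Proof.* Let $\omega$ be an ample class on $Y$, and put $\tau=p_1^*\sigma_0-p_2^*\sigma_0$. Since $\sigma_0\in N_{\mathbb C}$, Lemma 3.1(a),(b) and (5.2) give
$$\int_{\Sigma_0}\tau\bar\tau\,(\omega_1+\omega_2)^{2n-2}=0,\qquad\int_{\Sigma_0}\omega_1^{n+m+1}(\omega_1+\omega_2)^{k-1}=0,\qquad\int_{\Sigma_0}l_1^n\omega_1^ml_2^k>0 .$$
By the first equality and (P), every component of $\Sigma_0$ is Lagrangian for $\tau$. By the second, the first projection of every component has dimension at most $n+m$. Choose a component $L$ on which the third integral is positive, and put $Z_i=p_i(L)$.

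Then $Z_1$ has codimension exactly $k$, and $f(Z_1)=S$. Moreover, $f\circ p_2$ is generically finite on the general fibre of $L\to Z_1$. By (3.1), $Z_2$ also has codimension $k$.

*We claim that $f(Z_2)=S$.* By (3.1), the tangent spaces to the fibres of $L\to Z_1$ are the spaces $(T_zZ_2)^\perp$. So at a general point $z\in Z_2$ we have $\ker df_z\cap(T_zZ_2)^\perp=0$. Equivalently,
$$(\ker df_z)^\perp+T_zZ_2=T_zY .$$
The space $(\ker df_z)^\perp$ is spanned by the Hamiltonian vectors of functions pulled back from $S$. Their flows preserve $f$, and they sweep $Z_2$ over a neighbourhood of $z$ in $Y$. This proves the claim.

Thus $B=(f\times f)(L)\subset S\times S$ dominates both factors. Suppose that $B$ has codimension $j>0$. Take a very general point $v\in L$, with image $(b,b')$. Then $Y_b$ and $Y_{b'}$ are simple abelian varieties, $B$ is smooth at $(b,b')$, and $L\to B$ is a submersion at $v$, with fibre of dimension $j$.

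Pull back $j$ local equations of $B$ to $Y\times Y$. They vanish on the Lagrangian $L$, so their Hamiltonian vector fields are tangent to $L$. On $Y_b\times Y_{b'}$, these are $j$ independent translation-invariant vector fields. Hence the component through $v$ of the fibre of $L\to B$ is a translate of a $j$-dimensional abelian subvariety.

Its two projections lie in $Z_1\cap Y_b$ and $Z_2\cap Y_{b'}$. These are proper subsets of $Y_b$ and $Y_{b'}$, because $k\ge1$. By simplicity, both projections are points, which contradicts $j>0$.

So $L$ dominates $S\times S$, and $\int_Ll_1^nl_2^n>0$. The other components of $\Sigma_0$ contribute nonnegatively. By (5.1), the integer $I$ is positive. ∎

### Conclusion

Propositions 5.3 and 7.1 give
$$Q^n\le c\,2^n\binom nk\binom{2n}{n}\,n!\,.$$
We have $\binom nk\le2^{n-1}$, $\binom{2n}{n}\le4^n/\sqrt{\pi n}$ and $n!\le e\sqrt n\,(n/e)^n$. Therefore
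$$Q^n\le\frac{e}{2\sqrt\pi}\;c\,\Bigl(\frac{16n}{e}\Bigr)^n<c\,\Bigl(\frac{16n}{e}\Bigr)^n .$$
This proves Theorem A. ∎

In the situation of the Corollary, the segment from $g$ to $D$ lies in $\mathcal C$. By Theorem A and the hypothesis, it meets $R^\perp$ for no wall class $R$. By (F1), it lies in the Kähler cone. ∎

## 8. Proof of Theorem C

This section extends the Lagrangian plane computation of [HT09], replacing its Diophantine equations by a Cauchy–Schwarz inequality. For the use of the Looijenga–Lunts–Verbitsky (LLV) algebra to study Lagrangian planes in $K3^{[n]}$ type, see [Ob22].

### The LLV algebra

Let $\widetilde H=\mathbb R\mathbf a\oplus\Lambda_{\mathbb R}\oplus\mathbb R\mathbf b$, where $\mathbf a,\mathbf b$ are isotropic, orthogonal to $\Lambda$, and $q(\mathbf a,\mathbf b)=-1$. The LLV algebra $\mathfrak g\cong\mathfrak{so}(\widetilde H)$ acts on $H^{\rm even}(X,\mathbb R)$ [LL97]. We use the following facts.

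* The action preserves the Mukai pairing $\langle x,y\rangle=\sum_i(-1)^i\int x_{2i}\,y_{4n-2i}$.
* For $\gamma\in\Lambda_{\mathbb R}$, cup product with $\gamma$ is the element $e_\gamma\in\mathfrak g$ given by $\mathbf a\mapsto\gamma$, $\mu\mapsto q(\gamma,\mu)\mathbf b$, $\mathbf b\mapsto0$.
* The grading element $h\in\mathfrak g$ acts on $H^i$ by $i-2n$, and on $\mathbf a,\Lambda_{\mathbb R},\mathbf b$ by $-2,0,2$.
* The subalgebra $\mathfrak{so}(\Lambda_{\mathbb R})$ acts by derivations and contains the generator of the Hodge circle.
* The class $v=\sqrt{\operatorname{td}X}$ is killed by the stabilizer in $\mathfrak g$ of $\tilde v=\mathbf a+r_X\mathbf b$. This is the statement that $\mathcal O_X$ is atomic [Be23, Be25, Ma24].

The connected group generated by $\mathfrak{so}(H^{1,1}_{\mathbb R})$ preserves the cup product, the integral and the Hodge decomposition. It is transitive on the rays of $\mathcal C$. So the Hodge–Riemann relations hold for every class in $\mathcal C$.

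### The proof

Write $r=r_X$. We may assume $Q:=-q(\ell)>0$. Put $\lambda=-\ell/Q$, so that $\lambda|_P$ is the hyperplane class. Since $P$ is Lagrangian, its normal bundle is $\Omega_P$. Hence $(-1)^n[P]^2=n+1$ and $v|_P=\operatorname{td}(P)\,e^{-c_1(P)/2}$. Riemann–Roch on $\mathbb P^n$ gives
$$\int_Pe^{t\lambda}v=\mathsf p(t):=\binom{t+\frac{n-1}{2}}{n}.$$

Let $G$ be the simply connected group of the three-dimensional subalgebra $\mathfrak{so}(\langle\mathbf a,\lambda,\mathbf b\rangle)$. We claim that
$$\int_Pgv=\mathsf p\bigl(q(g\tilde v,\ell)\bigr)\qquad\text{for all }g\in G. \tag{8.1}$$
Let $\kappa$ span the stabilizer of $\tilde v$ in this subalgebra. Since $h\tilde v$ and $e_\lambda\tilde v$ are independent, $h,e_\lambda,\kappa$ form a basis. So the elements $\exp(xh)\exp(te_\lambda)\exp(y\kappa)$ fill a neighbourhood of the identity. For such an element both sides of (8.1) equal $\mathsf p(t)$, because $\kappa v=0$ and $h$ vanishes on $H^{2n}$. Both sides are real-analytic on $G$, which proves the claim.

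The vectors $\tilde v$ and $\lambda$ are orthogonal, with squares $-2r$ and $-1/Q$. A rotation of the plane they span gives $g\in G$ with
$$g\tilde v=\rho\lambda,\qquad\rho=\sqrt{2rQ}.$$
The class $w=gv$ is killed by the stabilizer of $\lambda$ in $\mathfrak g$. This stabilizer contains $h$, the generator of the Hodge circle, and $e_\eta$ for any $\eta\in\mathcal C\cap\ell^\perp$. Hence $w$ is a real $\eta$-primitive class of type $(n,n)$. So is $[P]$, since $\eta|_P=0$. Moreover
$$(-1)^n\int_Xw^2=\langle v,v\rangle=\chi(\mathcal O_X)=n+1,\qquad\int_Pw=\mathsf p(\rho).$$

By the Hodge–Riemann relations, $(-1)^n\int x^2$ is positive definite on real $\eta$-primitive $(n,n)$-classes. The Cauchy–Schwarz inequality gives $\mathsf p(\rho)\le n+1$. The polynomial $\mathsf p$ is strictly increasing for $t\ge\frac{n-1}2$, and $\mathsf p(\frac{n+3}2)=n+1$. So $\rho\le\frac{n+3}2$, which is the inequality of Theorem C.

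If equality holds, then $w=(-1)^n[P]$. For $\gamma\in\mathbb R\lambda$, formula (8.1) and the relation $\ell=-(Q/\rho)\,g\tilde v$ give
$$\int_Xe^\gamma\operatorname{td}X=\langle w,\,ge^\gamma v\rangle=\int_Pge^\gamma v=\mathsf p\Bigl(\rho\Bigl(1+\frac{q(\gamma)}{4r}\Bigr)\Bigr).$$
The left side is a polynomial in $q(\gamma)$ on all of $\Lambda_{\mathbb R}$ [Hu99, 1.11], so the identity holds for every $\gamma$. With $\rho=\frac{n+3}2$ it is the stated formula for $\chi(L)$. ∎
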